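\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{hyp}[thm]{Hypotheses}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\dd}{\mathsf d}
\newcommand{\uu}{{\bf u}}
\newcommand{\f}{{\bf f}}
\newcommand{\Lip}{{\rm Lip}_b(E)}
\newcommand{\RCD}{{\rm RCD}}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Per}{Per}

\begin{document}

\title[On the isoperimetric profile of invariant measures]{On the isoperimetric profile of invariant measures of Kolmogorov operators and of RCD spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
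\keywords{Invariant measures, isoperimetric profile, nonsymmetric diffusions, RCD spaces, concentration of measure, asymptotic behaviour}
\subjclass[2020]{Primary 47D07; Secondary 49Q20, 53C23, 60E15, 35B40}

\begin{abstract}
We prove that the isoperimetric profile $I$ of the invariant probability measure of a diffusion semigroup with Bakry--\'Emery curvature at least $K$ satisfies $-II''\ge K$. Neither symmetry of the semigroup nor smoothness of the space is needed, so the result covers Kolmogorov operators with nongradient drift and $\RCD(K,\infty)$ spaces. On $\RCD(K,N)$ spaces with an arbitrary finite reference measure we obtain the sharp inequality $-II''\ge K+(I')^2/(N-1)$. As a consequence, E.~Milman's equivalence between concentration, linear isoperimetry and spectral gap holds in all these settings, with universal constants.
\end{abstract}

\maketitle

\section{Introduction}

Isoperimetric inequalities are among the strongest tools for measuring how fast a diffusion reaches equilibrium, since they imply Poincar\'e, logarithmic Sobolev and concentration inequalities. For a probability measure $\mu$ they are all encoded in the \emph{isoperimetric profile} $I(v)$, the least perimeter of a set of measure $v$. On a smooth weighted manifold with curvature at least $K$ and effective dimension at most $N\in(1,+\infty]$, the profile satisfies
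\begin{equation}\label{goal}
-I\,I''\ge K+\frac{(I')^2}{N-1}
\end{equation}
in a weak sense. This inequality goes back to Bavard and Pansu \cite{BP}; see also \cite{Bayle,SZ}. When $K=0$ it shows that $I$ is concave. From this fact E.~Milman \cite{M09} deduced that, in nonnegative curvature, an arbitrarily weak concentration property implies a linear isoperimetric inequality, with a constant independent of the dimension.

The classical proofs of \eqref{goal} compute the second variation of the area of a minimizer, and rely on the regularity theory of geometric measure theory. Antonelli, Pasqualetto, Pozzetta and Semola \cite{APPS} extended \eqref{goal} to $\RCD(K,N)$ spaces with $N<+\infty$ whose reference measure is the Hausdorff measure $\mathscr H^N$. Parts of Milman's theory were recovered with semigroups by Ledoux \cite{Led} and with optimal transport by Gozlan, Roberto and Samson \cite{GRS}. These methods start from exponential or faster concentration, and they do not give the concavity of $I$; see also \cite[Section 8.7]{BGL}.

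The problem considered here is whether the concavity of $I$, and with it Milman's theorem, follows from the curvature condition on the semigroup alone. To our knowledge, this has remained open in two basic settings. The first consists of $\RCD(K,N)$ spaces with a general reference measure, and in particular of the case $N=+\infty$. The second consists of Kolmogorov operators
\begin{equation}\label{oper}
\A f=\Delta f+\langle b,\nabla f\rangle
\end{equation}
whose drift $b$ is not a gradient. There the invariant measure is not explicit, and the curvature of $\A$ is not the curvature of the weighted space. On $\R^d$, for instance, $\A$ has nonnegative curvature exactly when $b$ is \emph{dissipative}:
\[
\langle b(x)-b(y),x-y\rangle\le0,\qquad x,y\in\R^d.
\]
Nevertheless, its invariant measure may fail to be log-concave (Example \ref{ex-saddle}). The functional inequalities for such measures in \cite{Mon,MW} require strict dissipativity at large distances.

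Our method has a parallel in the work of Addona, Angiuli and Lorenzi \cite{AAL} on weakly coupled systems $D_t\uu=\A\uu+C\uu$ with $\langle Cy,y\rangle\le0$. They dominate the modulus of the vector solution by the scalar semigroup $T(t)$ associated with $\A$, and integrate against the invariant measure of $T(t)$. For a stationary solution no loss is possible in the resulting inequality, and this determines the solution. The gradient of $T(t)f$ solves a system of the same kind (on $\R^d$, $C$ is the transposed Jacobian matrix of $b$), and the domination becomes Bakry's estimate
\begin{equation}\label{dom}
|\nabla T(t)f|\le e^{-Kt}\,T(t)|\nabla f|.
\end{equation}
Here an isoperimetric minimizer $A$ plays a role similar to that of the stationary solution. Once integrated, \eqref{dom} says that the superlevel sets of $T(t)\chi_A$ have, on average, perimeter at most $e^{-Kt}\Per(A)$. By invariance, their average measure is exactly $\mu(A)$. Minimality leaves almost no room for loss, and this forces their measures to be asymptotically Gaussian with variance $2t\Per(A)^2$. A Taylor expansion of the profile then gives \eqref{goal} with $N=+\infty$.

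In this way Theorem \ref{thm-main} proves that $-II''\ge K$ under hypotheses which include both settings. Theorem \ref{thm-N} proves the full inequality \eqref{goal} on every $\RCD(K,N)$ space of finite measure. Equality holds for Gaussian measures and round spheres, respectively. For $K=0$, Theorem \ref{thm-milman} and Corollary \ref{coro-gap} show that concentration, the Cheeger constant and the spectral gap determine each other up to universal factors. In particular, \emph{every} invariant probability measure of a smooth dissipative drift satisfies a Poincar\'e inequality, as log-concave measures do \cite{Bob,KLS}. We do not treat infinite measures, and we obtain the dimensional term only for symmetric semigroups.

Section \ref{sect:2} contains the hypotheses and the estimates for $T(t)\chi_A$. The differential inequalities are proved in Section \ref{sect:3}. Section \ref{sect:4} deals with concentration and with the long time behaviour of solutions, including those of the systems in \cite{AAL}. An elementary lemma on functions of one variable is left to the appendix.

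\subsection*{Notation}
If $(E,\dd)$ is a metric space, $\Lip$ is the set of bounded Lipschitz functions on $E$ and $\lip f(x)=\limsup_{y\to x}|f(y)-f(x)|/\dd(x,y)$. Integrals with respect to $\mu$ are taken over $E$, and $\chi_A$ is the indicator function of $A$. The standard Gaussian measure on $\R$ is $\gamma$, its density is $\phi$ and its distribution function is $\Phi$. We set $\U=\phi\circ\Phi^{-1}$ and $\U(0)=\U(1)=0$. Since $\U''=-1/\U\le-2$ in $(0,1)$, we have $\U(s)\ge s(1-s)$, that is,
\begin{equation}\label{gauss}
\Phi(1-\Phi)\le\phi.
\end{equation}
Finally, $\sigma=\sigma(t)=\sqrt{(e^{2Kt}-1)/K}$, with $\sigma(t)=\sqrt{2t}$ if $K=0$. Thus $\sigma^2=2t+o(t)$ as $t\to0^+$, and $(e^{-Kt}\sigma)'=e^{-Kt}/\sigma$.

\section{Hypotheses and preliminary results}\label{sect:2}

The following assumptions are in force in the whole paper.

\begin{hyp}\label{hyp-base}
\begin{enumerate}[\rm(i)]
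\item $(E,\dd)$ is a complete separable metric space with more than one point, and $\mu$ is a Borel probability measure with full support;
\item $T(t)$ is a strongly continuous semigroup of positive operators in $L^1_\mu$, with $T(t)1=1$ and $\int T(t)f\,d\mu=\int f\,d\mu$;
\item to each $f\in\Lip$ there corresponds a function $0\le|\nabla f|\le\lip f$, defined $\mu$-a.e., whose essential supremum is the Lipschitz constant of $f$, and $|\nabla\Psi(f)|=|\Psi'(f)||\nabla f|$ for $\Psi\in C^1(\R)$;
\item $T(t)$ maps $\Lip$ into itself and \eqref{dom} holds $\mu$-a.e., for a constant $K\in\R$;
\item if $f\in\Lip$, $u_t=T(t)f$, $\Psi\in C^2(\R)$ and $0\le s\le t$, then in $L^1_\mu$
\[
T(s)\Psi(u_{t-s})-\Psi(u_t)=\int_0^sT(r)\big(\Psi''(u_{t-r})|\nabla u_{t-r}|^2\big)\,dr.
\]
\end{enumerate}
\end{hyp}

Symmetry is not assumed. By (ii), $T(t)$ is a contraction in every space $L^p_\mu$.

\begin{prop}\label{prop-classes}
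Hypotheses \ref{hyp-base} hold in each of the following cases.
\begin{enumerate}[\rm(a)]
\item $E$ is a connected complete Riemannian manifold, $b$ is a smooth vector field with ${\rm Ric}(y,y)-\langle\nabla_yb,y\rangle\ge K|y|^2$ for all tangent vectors $y$, $T(t)$ is the diffusion semigroup of \eqref{oper}, and $\mu$ is an invariant probability measure for it.
\item $(E,\dd,\mu)$ is an $\RCD(K,\infty)$ space satisfying {\rm(i)}, and $T(t)$ is its heat semigroup.
\end{enumerate}
\end{prop}

\begin{proof}
In case (a) the diffusion $X$ does not explode and has positive transition densities, so $\mu$ is equivalent to the volume measure. Properties (i)--(iii) are then standard, with the Riemannian gradient. Estimate \eqref{dom} for $f\in C^1_b$ is \cite[Theorem 2.3.1]{Wang}, and it extends to $\Lip$ by mollification. By It\^o's formula,
\[
\Psi(u_{t-s}(X_s))-\int_0^s\big(\Psi''(u_{t-r})|\nabla u_{t-r}|^2\big)(X_r)\,dr,\qquad 0\le s\le t,
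\]
is a local martingale. It is bounded, hence a martingale, and this gives (v).

In case (b), $|\nabla f|$ is the minimal weak upper gradient. For (ii) and (iii), the latter containing the Sobolev-to-Lipschitz property, see \cite{AGS}. Property (iv) is due to Savar\'e \cite{Sav}. For (v), differentiate in $s<t$ and use the formula $\Delta\Psi(u)=\Psi'(u)\Delta u+\Psi''(u)|\nabla u|^2$, valid for $u\in D(\Delta)\cap\Lip$.
\end{proof}

\begin{defi}
The \emph{perimeter} of a Borel set $A$ is
\[
\Per(A)=\inf\Big\{\liminf_{k\to+\infty}\int\lip f_k\,d\mu:\ f_k\in\Lip,\ f_k\to\chi_A\text{ in }L^1_\mu\Big\}.
\]
The \emph{isoperimetric profile} is $I(v)=\inf\{\Per(A):\mu(A)=v\}$, $v\in[0,1]$, where $\inf\varnothing=+\infty$.
\end{defi}

This is the usual perimeter of a metric measure space \cite{ADG}. By a diagonal argument it is lower semicontinuous with respect to convergence in $L^1_\mu$, and the infimum defining it is attained by some sequence. Moreover, $I(v)=I(1-v)$ and $I(0)=0$.

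\begin{lemm}\label{lem-level}
If $g:E\to\R$ is $1$-Lipschitz and $m(r)=\mu(g>r)$, then $I(m(r))\le-m'(r)$ for a.e. $r\in\R$.
\end{lemm}

\begin{proof}
Let $m$ be differentiable at $r$, so that $\mu(g=r)=0$. The functions $f_\delta=\min\{1,(g-r)^+/\delta\}$ converge to $\chi_{\{g>r\}}$ as $\delta\to0^+$, and $\int\lip f_\delta\,d\mu\le(m(r)-m(r+\delta))/\delta$.
\end{proof}

The next estimates are due to Bakry and Ledoux \cite{BL} for symmetric semigroups; see \cite{AM,DM} for $\RCD$ spaces. We give the proof to show that only domination and invariance are needed.

\begin{prop}\label{prop-BL}
Let $0<\mu(A)<1$ and $t>0$. Then $T(t)\chi_A=\Phi(w)$ $\mu$-a.e., for a function $w:E\to\R$ with Lipschitz constant at most $1/\sigma(t)$, and
\begin{equation}\label{upper}
\int\phi(w)\,d\mu\le e^{-Kt}\sigma(t)\Per(A).
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1.} Let $f\in\Lip$ take values in a compact subinterval of $(0,1)$. Set $u_t=T(t)f$ and $\Lambda(s)=T(s)\U(u_{t-s})$. By Hypothesis \ref{hyp-base}(v), the Cauchy--Schwarz inequality and \eqref{dom},
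\[
-\Lambda\Lambda'=T(s)\big(\U(u_{t-s})\big)\,T(s)\bigg(\frac{|\nabla u_{t-s}|^2}{\U(u_{t-s})}\bigg)
\ge\big(T(s)|\nabla u_{t-s}|\big)^2\ge e^{2Ks}|\nabla u_t|^2.
\]
Integration over $s\in(0,t)$ gives
\begin{equation}\label{reverse}
\sigma(t)|\nabla u_t|\le\U(u_t).
\end{equation}
Hence $\Phi^{-1}(u_t)$ is $1/\sigma(t)$-Lipschitz. Now integrate the identity in (v) against $\mu$. Invariance, \eqref{reverse} and \eqref{dom} yield
\begin{align}
\int\U(u_t)\,d\mu-\int\U(f)\,d\mu&=\int_0^t\!\!\int\frac{|\nabla u_s|^2}{\U(u_s)}\,d\mu\,ds\notag\\
&\le\int_0^t\frac{e^{-Ks}}{\sigma(s)}\,ds\int|\nabla f|\,d\mu
\le e^{-Kt}\sigma(t)\int\lip f\,d\mu.\label{integrated}
\end{align}

\emph{Step 2.} Choose $f_k\in\Lip$ converging to $\chi_A$ in $L^1_\mu$, with $\int\lip f_k\,d\mu\to\Per(A)$. By truncation we may assume that $1/k\le f_k\le1-1/k$. The functions $w_k=\Phi^{-1}(T(t)f_k)$ are $1/\sigma(t)$-Lipschitz. They are bounded at any fixed point: otherwise a subsequence of $T(t)f_k$ would tend pointwise to $0$ or to $1$, whereas its integral tends to $\mu(A)$. Since $E$ is separable, a subsequence of $(w_k)$ converges pointwise to a $1/\sigma(t)$-Lipschitz function $w$, and $\Phi(w)=T(t)\chi_A$ a.e. As $\int\U(f_k)\,d\mu\to0$, \eqref{upper} follows from \eqref{integrated}.
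\end{proof}

For $\RCD$ spaces, a compactness result similar to the one used in the next proof can be found in \cite{AH}.

\begin{prop}\label{prop-min}
On $(0,1)$ the function $I$ is lower semicontinuous, positive and not identically $+\infty$. If $I(v)<+\infty$, there is a set $A$ with $\mu(A)=v$ and $\Per(A)=I(v)$.
\end{prop}

\begin{proof}
Suppose that $\mu(A_k)\to v\in(0,1)$ and $\Per(A_k)\le M$. Along a subsequence, $\chi_{A_k}$ converges weakly in $L^2_\mu$ to a function $0\le f\le1$. For fixed $t>0$ the functions $T(t)\chi_{A_k}$ are bounded and equi-Lipschitz, and they converge weakly to $T(t)f$. Each of their subsequences has a pointwise convergent subsequence, so the convergence is strong. From \eqref{upper} we get $\int\U(T(t)f)\,d\mu\le e^{-Kt}\sigma(t)M$. Letting $t\to0^+$, we find that $f=\chi_A$ for some set $A$. The $L^2_\mu$-norms of $\chi_{A_k}$ converge to that of $\chi_A$, so $\chi_{A_k}\to\chi_A$ strongly.

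The lower semicontinuity of the perimeter now gives both that of $I$ and the existence of minimizers. A minimizer has positive perimeter by \eqref{upper}. Finally, Lemma \ref{lem-level} with $g=\dd(\cdot,x_0)$ and $r$ small provides a finite value of $I$ in $(0,1)$.
\end{proof}

\section{The isoperimetric profile}\label{sect:3}

We can now state the main result.

\begin{thm}\label{thm-main}
Under Hypotheses \ref{hyp-base}, $I$ is finite, positive and locally semiconcave in $(0,1)$, and
\[
I''\le-\frac KI
\]
in the sense of distributions. In particular, $I$ is concave on $[0,1]$ if $K\ge0$.
\end{thm}

A function $J$, of class $C^2$ near $v\in(0,1)$, \emph{touches $I$ from below at $v$} if $J(v)=I(v)$ and $J\le I$ near $v$. The theorem rests on the following proposition.

\begin{prop}\label{prop-touch}
If $J$ touches $I$ from below at $v$, then $J(v)J''(v)\le-K$.
\end{prop}

\begin{proof}
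Set $p=I(v)\in(0,+\infty)$ and let $A$ be a minimizer of measure $v$. After multiplication by a cut-off function, we may assume that $J\in C^2(\R)$ is supported in $(0,1)$ and that $0\le J\le I$ on $[0,1]$. The argument has three steps.

\emph{Step 1: the law of $w$.} For $t>0$ let $w$ be as in Proposition \ref{prop-BL}. Let $\nu$ be the image of $\mu$ under $w$, and set $W(z)=\mu(w>z)=\nu((z,+\infty))$. Invariance and \eqref{upper} give
\begin{equation}\label{two}
\int_\R\Phi\,d\nu=v,\qquad\int_\R\phi\,d\nu\le e^{-Kt}\sigma p.
\end{equation}
Lemma \ref{lem-level}, applied to $\sigma w$, shows that $-W'\ge\sigma I(W)\ge\sigma J(W)$ a.e. Hence
\begin{equation}\label{split}
\nu=\sigma J(W(z))\,dz+\nu_0
\end{equation}
for a nonnegative measure $\nu_0\le\nu$. Set $\delta=\int_\R\phi\,d\nu_0$. The inequality in \eqref{two} becomes
\begin{equation}\label{budget}
\int_\R J(W)\,d\gamma+\frac\delta\sigma\le e^{-Kt}p.
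\end{equation}

\emph{Step 2: $W$ is almost affine.} For a finite nonnegative measure $\kappa$ on $\R$, let
\[
H_\kappa(z)=\int_\R\big(\chi_{(z,+\infty)}(y)-\Phi(y)\big)\,\kappa(dy).
\]
By Fubini's theorem and \eqref{gauss},
\begin{equation}\label{H}
\int_\R H_\kappa\,d\gamma=0,\qquad
\int_\R|H_\kappa|\,d\gamma\le2\int_\R\Phi(1-\Phi)\,d\kappa\le2\int_\R\phi\,d\kappa.
\end{equation}
Since $H_\nu=W-v$, formula \eqref{split} gives
\begin{equation}\label{Wexp}
W=v+\sigma Y+H_{\nu_0},\qquad
Y(z)=\int_\R\big(\chi_{(z,+\infty)}(y)-\Phi(y)\big)J(W(y))\,dy.
\end{equation}
The function $Y$ has mean zero with respect to $\gamma$, and $|Y(z)|\le\|J\|_\infty(|z|+1)$. By \eqref{two} and \eqref{H},
\begin{equation}\label{L1}
\int_\R|W-v|\,d\gamma\le2e^{-Kt}\sigma p.
\end{equation}
As $W$ is monotone, it follows that $W(y)\to v$ for every $y$ when $t\to0^+$. By dominated convergence,
\begin{equation}\label{Ylim}
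Y(z)\to p\int_\R\big(\chi_{(z,+\infty)}(y)-\Phi(y)\big)\,dy=-pz,
\end{equation}
pointwise and in $L^2_\gamma$.

\emph{Step 3: conclusion.} The function $J''$ is bounded and continuous. Taylor's formula, \eqref{Ylim} and dominated convergence give
\[
\int_\R J(v+\sigma Y)\,d\gamma=p+\tfrac12J''(v)p^2\sigma^2+o(\sigma^2).
\]
By \eqref{H} and \eqref{Wexp}, replacing $v+\sigma Y$ with $W$ changes this integral by at most $2\|J'\|_\infty\delta$. Therefore \eqref{budget} implies that
\begin{equation}\label{final}
\tfrac12J''(v)p^2\sigma^2+\delta\Big(\frac1\sigma-2\|J'\|_\infty\Big)\le(e^{-Kt}-1)p+o(\sigma^2).
\end{equation}
The term containing $\delta$ is nonnegative for small $t$. We drop it, divide by $t$ and let $t\to0^+$, obtaining $J''(v)p^2\le-Kp$.
\end{proof}

For later use, note that \eqref{final} also bounds the defect $\delta$. As $t\to0^+$,
\begin{equation}\label{defect}
\delta=O(\sigma^3),\qquad\int_\R J(W)\,d\gamma=p+\tfrac12J''(v)p^2\sigma^2+o(\sigma^2).
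\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Proposition \ref{prop-min}, the function $\Theta=-K/I$ (with $1/\infty=0$) is locally bounded in $(0,1)$. Proposition \ref{prop-touch} and Lemma \ref{lem-app} show that $I$ is finite and locally semiconcave. Thus $\Theta$ is continuous, and the same lemma gives $I''\le\Theta$. If $K\ge0$, then $I$ is concave in $(0,1)$, and hence on $[0,1]$, because $I\ge0$ and $I(0)=I(1)=0$.
\end{proof}

The next example shows that, even on $\R^2$, Theorem \ref{thm-main} is not a statement about log-concave measures.

\begin{example}\label{ex-saddle}
Let $V(x)=V_0(|x|)$ be smooth on $\R^2$, with $V_0=0$ on $[0,1]$, $V_0''>0$ on $(1,+\infty)$ and $V_0''=1$ on $[4,+\infty)$. Let $a$ solve $a''+(r^{-1}-V_0')a'-4r^{-2}a=0$, with $a(r)=r^2/2$ for $r\le1$. In polar coordinates $(r,\alpha)$, set $\eta=a(r)\sin2\alpha$. Then $\eta=x_1x_2$ for $|x|\le1$ and ${\rm div}(e^{-V}\nabla\eta)=0$, so $e^{-V}\nabla\eta=\nabla^\perp\psi$ for a smooth function $\psi$. Fix a smooth function $\vartheta$, supported in $\{|x|<3\}$ and equal to $1$ for $|x|\le2$, and define
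\[
\varrho=e^{-V}(1+\varepsilon\vartheta\eta),\qquad
b=-\nabla V+\varepsilon\,\frac{\nabla(\vartheta\eta)-e^V\nabla^\perp(\vartheta\psi)}{1+\varepsilon\vartheta\eta}.
\]
The last term is supported in $\{2\le|x|\le3\}$, where $D^2V$ is positive definite, and it is $O(\varepsilon)$ in $C^1$. Hence $b$ is dissipative and globally Lipschitz for small $\varepsilon>0$. The field $\nabla\varrho-\varrho b=\varepsilon\nabla^\perp(\vartheta\psi)$ is divergence free, so the normalization of $\varrho\,dx$ is the invariant measure of $\A$. Its profile is concave. However, $\varrho=1+\varepsilon x_1x_2$ near the origin, so $\varrho$ is not even quasi-concave.
\end{example}

\subsection{The dimensional term}
In this subsection we are in case (b) of Proposition \ref{prop-classes}, and the space is $\RCD(K,N)$ for some $N\in(1,+\infty)$. No relation between $\mu$ and any Hausdorff measure is assumed.

\begin{thm}\label{thm-N}
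If $J$ touches $I$ from below at $v\in(0,1)$, then
\[
-J(v)J''(v)\ge K+\frac{J'(v)^2}{N-1}.
\]
Consequently, $\psi=I^{N/(N-1)}$ satisfies $-\psi''\ge\frac{KN}{N-1}\psi^{(2-N)/N}$ in the sense of distributions in $(0,1)$. In particular, $\psi$ is concave if $K\ge0$.
\end{thm}

We need two known facts. Let $\mathscr T$ be the set of functions $f\in\Lip\cap D(\Delta)$ with $\Delta f\in W^{1,2}\cap L^\infty_\mu$. It is preserved by $T(t)$. It is also preserved by composition with smooth functions, since $|\nabla f|^2\in W^{1,2}$ for $f\in\mathscr T$ \cite{Sav}. Moreover, the Bochner inequality of \cite{EKS}, after one integration by parts, states that
\begin{equation}\label{bochner}
\int\Big(\tfrac12|\nabla g|^2\Delta\zeta+\big(\zeta\Delta g+\langle\nabla\zeta,\nabla g\rangle\big)\Delta g\Big)d\mu
\ge\int\zeta\Big(K|\nabla g|^2+\frac{(\Delta g)^2}N\Big)d\mu
\end{equation}
for all $g,\zeta\in\mathscr T$ with $\zeta\ge0$.

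Given $u=T(t)f=\Phi(w)$, set
\[
\theta=\frac{\sigma^2|\nabla u|^2}{\phi(w)^2},\qquad
F(t)=\int\phi(w)\,d\mu,\qquad G(t)=\frac1{\sigma^2}\int\phi(w)\theta\,d\mu.
\]
We also introduce the polynomials
\[
P(\theta)=-\tfrac N4(3-\theta)^2+(3-\theta)\theta-\theta^2,\qquad Q(\theta)=(3-\theta)\theta,
\]
for which $P(1)=1-N$ and $Q(1)=2$. The next computation is modelled on Villani's proof of the concavity of entropy power \cite{Vil}. Applying Bochner's inequality to a function of $w$ is Bakry's self-improvement device; see \cite{BGL}.

\begin{prop}\label{prop-FG}
Let $f=\chi_A$ with $0<\mu(A)<1$. Then $0\le\theta\le1$. For every $k\in\R$ and $0<t_1<t_2$,
\begin{equation}\label{FG}
\big[FG\big]_{t_1}^{t_2}\le-2\int_{t_1}^{t_2}F\bigg\{KG+\int\phi(w)\Big(\frac{k^2}{\sigma^2}P(\theta)+\frac k{\sigma^3}wQ(\theta)\Big)d\mu\bigg\}dt.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1.} We first take $f\in\mathscr T$ with values in a compact subinterval of $(0,1)$. Then $w\in\mathscr T$, and $\theta\le1$ by \eqref{reverse}. Write $a=\Delta w$, $\Gamma=|\nabla w|^2=\theta/\sigma^2$ and $\phi=\phi(w)$, so that $\Delta u=\phi\,(a-w\Gamma)$. We have $F'=G=\int|\nabla u|^2\U(u)^{-1}d\mu$ and $\U'(u)=-w$. Hence
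\begin{equation}\label{Gprime}
G'=\int\big(2\langle\nabla w,\nabla\Delta u\rangle+w\Gamma\Delta u\big)d\mu
=-\int\phi\,(2a-w\Gamma)(a-w\Gamma)\,d\mu.
\end{equation}

Fix $t$ and set $\beta=k\sigma$. In \eqref{bochner} take $g=\int_0^we^{\beta s}ds$ and $\zeta=\phi\,e^{-2\beta w}$. Then
\begin{gather*}
|\nabla g|^2=e^{2\beta w}\Gamma,\qquad\Delta g=e^{\beta w}(a+\beta\Gamma),\qquad
\langle\nabla\zeta,\nabla g\rangle=-(w+2\beta)\zeta e^{\beta w}\Gamma,\\
\Delta\zeta=\zeta\big[-(w+2\beta)a+\big((w+2\beta)^2-1\big)\Gamma\big].
\end{gather*}
The integrand on the left-hand side of \eqref{bochner} is therefore
\[
\phi\Big[\tfrac12(2a-w\Gamma)(a-w\Gamma)-\tfrac12\Gamma^2-\beta\Gamma(a-w\Gamma)+\beta^2\Gamma^2\Big].
\]
In view of \eqref{Gprime}, we obtain
\[
-\frac12\Big(G'+\int\phi\,\Gamma^2d\mu\Big)\ge KG+\int\phi\Big[\frac{(a+\beta\Gamma)^2}N+\beta\Gamma(a-w\Gamma)-\beta^2\Gamma^2\Big]d\mu.
\]
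Since $\int\phi\,(a-w\Gamma)\,d\mu=\int\Delta u\,d\mu=0$, we may subtract $3\beta\sigma^{-2}(a-w\Gamma)$ inside the last bracket. With $y=a+\beta\Gamma$, the bracket becomes
\[
\frac{y^2}N-\beta\Big(\frac3{\sigma^2}-\Gamma\Big)\big(y-(\beta+w)\Gamma\big)-\beta^2\Gamma^2.
\]
Its minimum over $y\in\R$ is $k^2\sigma^{-2}P(\theta)+k\sigma^{-3}wQ(\theta)$. Finally, $G^2\le F\int\phi\,\Gamma^2d\mu$, so
\[
(FG)'=G^2+FG'\le F\Big(G'+\int\phi\,\Gamma^2d\mu\Big).
\]
This proves \eqref{FG} for such $f$.

\emph{Step 2.} Let $f_j\in\Lip$ converge to $\chi_A$ in $L^2_\mu$, with $1/j\le f_j\le1-1/j$. Replacing $f_j$ with $\int\omega_j(s)T(s)f_j\,ds$, where $\omega_j$ is a smooth probability density supported in $(0,1/j)$, we may assume that $f_j\in\mathscr T$. For each $t>0$, $T(t)f_j\to T(t)\chi_A$ in $W^{1,2}$. Thus the corresponding functions $w$ and $\theta$ converge in measure. All the integrands in \eqref{FG} are bounded, uniformly in $j$ and $t\in[t_1,t_2]$, so we can pass to the limit.
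\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-N}]
We keep the notation of the proof of Proposition \ref{prop-touch}, and take $f=\chi_A$ for the minimizer $A$. All the expansions below refer to $t\to0^+$.

\emph{Step 1: $F$ and $G$.} By \eqref{split} and \eqref{defect}, $F=\sigma p+O(\sigma^3)$. The coarea formula \cite{ADG} gives
\[
\int|\nabla u|\,d\mu\ge\int_0^1\Per(\{u>s\})\,ds\ge\int_\R J(W)\,d\gamma.
\]
By the Cauchy--Schwarz inequality and \eqref{defect},
\begin{equation}\label{lowerFG}
FG\ge\Big(\int|\nabla u|\,d\mu\Big)^2\ge p^2+2J''(v)p^3t+o(t).
\end{equation}
On the other hand, $\sigma^2G\le F$. Hence $FG\to p^2$ and
\[
\int\phi(w)(1-\theta)\,d\mu=\frac{F^2-\sigma^2FG}F=O(\sigma^3).
\]
Let $L=\sigma^{-1/2}$, so that $L\phi(L)$ tends to zero faster than any power of $\sigma$. Separating the regions $\{|w|\le L\}$ and $\{|w|>L\}$, we find
\begin{equation}\label{theta}
\int(1+|w|)\phi(w)(1-\theta)\,d\mu=o(\sigma^2).
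\end{equation}

\emph{Step 2: the first moment.} By \eqref{split},
\[
\int w\phi(w)\,d\mu=\sigma\int_\R zJ(W)\,d\gamma+\int_\R z\phi\,d\nu_0.
\]
Recall that $\delta=O(\sigma^3)$, $\nu_0(\R)\le1$, $|H_{\nu_0}|\le1$ and $\int_\R|H_{\nu_0}|\,d\gamma\le2\delta$. Splitting again at $|z|=L$, we see that $\int_\R|z|\phi\,d\nu_0$ and $\int_\R|z||H_{\nu_0}|\,d\gamma$ are $o(\sigma^2)$. Therefore \eqref{Wexp} and \eqref{Ylim} yield
\begin{equation}\label{moment}
\int w\phi(w)\,d\mu=\sigma\int_\R zJ(v+\sigma Y)\,d\gamma+o(\sigma^2)=-\sigma^2J'(v)p+o(\sigma^2).
\end{equation}

\emph{Step 3: conclusion.} By \eqref{theta}, replacing $P(\theta)$ and $Q(\theta)$ with $P(1)$ and $Q(1)$ changes the time integrand in \eqref{FG} by $o(1)$. By \eqref{moment}, that integrand equals
\[
p^2\big(K-(N-1)k^2-2kJ'(v)\big)+o(1).
\]
Choose $k=-J'(v)/(N-1)$ and let $t_1\to0^+$. We obtain
\[
F(t)G(t)\le p^2-2tp^2\Big(K+\frac{J'(v)^2}{N-1}\Big)+o(t).
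\]
Comparison with \eqref{lowerFG} proves the first assertion. If $\widetilde J$ touches $\psi$ from below at $v$, then $J=\widetilde J^{(N-1)/N}$ touches $I$ from below there, and the first assertion reads $\widetilde J''(v)\le-\frac{KN}{N-1}\psi(v)^{(2-N)/N}$. Lemma \ref{lem-app} completes the proof.
\end{proof}

\section{Concentration and asymptotic behaviour}\label{sect:4}

In this section Hypotheses \ref{hyp-base} hold with $K=0$. The \emph{Cheeger constant} is
\[
h=\inf_{0<v<1}\frac{I(v)}{\min\{v,1-v\}}.
\]

\begin{thm}\label{thm-milman}
We have $h=2I(1/2)>0$. Moreover, let $r>0$ and $0\le\varepsilon<1/2$. If
\[
\mu\big(\{x:\dd(x,B)>r\}\big)\le\varepsilon
\]
for every Borel set $B$ with $\mu(B)\ge1/2$, then
\[
h\ge\frac{1-2\varepsilon}{7r}.
\]
\end{thm}

\begin{proof}
The first claim follows from the concavity, symmetry and positivity of $I$. For the second we use the semigroup at the single volume $1/2$, as in \cite{M09}. Let $A$ be a minimizer of measure $1/2$, choose $t$ with $\sigma(t)=r$, and define $w$ and $W$ as in Proposition \ref{prop-touch}. Passing to the complement of $A$ changes the sign of $w$, so we may assume that $\mu(w\le0)\ge1/2$. Since $w$ is $1/r$-Lipschitz, the assumption gives $W(z)\le\varepsilon$ for $z\ge1$. The mean of $W$ is $1/2$, and \eqref{L1}, which holds for all $t>0$, yields
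\[
rh\ge\int_\R\Big|W-\frac12\Big|\,d\gamma=2\int_\R\Big(\frac12-W\Big)^+d\gamma\ge(1-2\varepsilon)\Phi(-1).
\]
It remains to note that $\Phi(-1)>1/7$.
\end{proof}

For smooth weighted manifolds the bound holds without the factor $7$ \cite{M11}. We have not tried to optimize it.

Let $\lambda_1$ be the largest constant such that
\[
\lambda_1{\rm Var}_\mu(f)\le\int(\lip f)^2d\mu,\qquad f\in\Lip.
\]
In both cases of Proposition \ref{prop-classes}, $\lip f$ can be replaced here by $|\nabla f|$; in case (b) this is the density in energy of Lipschitz functions (see \cite{AGS}). Let
\[
\ell=\sup\Big\{\inf_{c\in\R}\int|g-c|\,d\mu:\ g\in\Lip\text{ is $1$-Lipschitz}\Big\}.
\]

\begin{coro}\label{coro-gap}
The number $\ell$ is finite, and
\[
\frac1{56\,\ell}\le h\le\frac1\ell,\qquad\frac1{(112\,\ell)^2}\le\lambda_1\le\frac1{\ell^2}.
\]
In both cases of Proposition \ref{prop-classes},
${\rm Var}_\mu(T(t)f)\le e^{-2\lambda_1t}{\rm Var}_\mu(f)$ for all $f\in L^2_\mu$ and $t>0$.
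\end{coro}

\begin{proof}
Let $g$ be $1$-Lipschitz, with median $c$, and let $m(r)=\mu(g>r)$. By Lemma \ref{lem-level},
\[
h\int|g-c|\,d\mu=h\int_\R\min\{m,1-m\}\,dr\le-\int_\R m'\,dr\le1.
\]
Hence $\ell\le1/h$. If $\mu(B)\ge1/2$, then $0$ is a median of every truncation of $\dd(\cdot,B)$, so $\int\dd(\cdot,B)\,d\mu\le\ell$. Theorem \ref{thm-milman} thus applies with $r=4\ell$ and $\varepsilon=1/4$, and gives $h\ge1/(56\ell)$. The lower bound on $\lambda_1$ follows from Cheeger's inequality $\lambda_1\ge h^2/4$ (see \cite{DM}). The upper bound follows by testing with $1$-Lipschitz functions. Finally, Hypothesis \ref{hyp-base}(v) with $\Psi(s)=s^2$ gives $\frac d{dt}{\rm Var}_\mu(T(t)f)=-2\int|\nabla T(t)f|^2d\mu$ for $f\in\Lip$. The last claim follows from this identity and a density argument.
\end{proof}

On $\R^d$ we have $\ell\le\int|x-x_0|\,d\mu$ for any $x_0$. Corollary \ref{coro-gap} therefore extends the first-moment bound of \cite{KLS,Bob} from log-concave measures to the invariant measures of all smooth dissipative drifts.

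We now return to the systems of \cite{AAL}. Assume \cite[Hypotheses 2.1]{AAL}, with the identity as diffusion matrix and with $b$ smooth and dissipative. Thus the matrix $C=(c_{ij})$ satisfies $\langle Cy,y\rangle\le0$ and has nonnegative off-diagonal entries, and no proper nonempty set of equations decouples from the others. Let ${\bf T}(t)$ be the semigroup of $D_t\uu=\A\uu+C\uu$ in $C_b(\R^d;\R^m)$. By \cite[Lemma 2.2, Remark 3.3 and Theorem 3.5]{AAL}, there is a unit vector $\xi$ with positive entries such that $C\xi=C^*\xi=0$, and $\mathcal M_\f=\int\langle\f,\xi\rangle\,d\mu$ is conserved by ${\bf T}(t)$. The convergence of ${\bf T}(t)\f$ to $\mathcal M_\f\xi$ is proved in \cite[Theorem 4.4]{AAL}, without a rate.

\begin{thm}\label{thm-system}
Under these assumptions there is $\omega>0$ such that
\[
\|{\bf T}(t)\f-\mathcal M_\f\xi\|_{L^2_\mu}\le e^{-\omega t}\|\f-\mathcal M_\f\xi\|_{L^2_\mu},\qquad t>0,\ \f\in C_b(\R^d;\R^m).
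\]
\end{thm}

\begin{proof}
Let $S=-(C+C^*)/2\ge0$. Since $S\xi=0$,
\[
\langle Sy,y\rangle=\frac14\sum_{i\ne j}(c_{ij}+c_{ji})\xi_i\xi_j\Big(\frac{y_i}{\xi_i}-\frac{y_j}{\xi_j}\Big)^2.
\]
As the system does not decouple, this vanishes on all of $\R^d$ only if $y\in\R\xi$. Hence the matrix $\int S(1+\|S\|)^{-1}d\mu$ is bounded from below on $\xi^\perp$ by some $\kappa>0$.

Set $\uu(t)={\bf T}(t)\f-\mathcal M_\f\xi$ and $\bar\uu=\int\uu\,d\mu\in\xi^\perp$. Then
\[
\kappa|\bar\uu|^2\le2\int\langle S\uu,\uu\rangle\,d\mu+2\int|\uu-\bar\uu|^2d\mu.
\]
The Poincar\'e inequality of Corollary \ref{coro-gap} extends to bounded $C^1$ functions by a cut-off argument. Therefore
\[
\omega\int|\uu|^2d\mu\le\int\big(|\nabla\uu|^2+\langle S\uu,\uu\rangle\big)d\mu,\qquad
\omega=\min\Big\{\frac{\kappa\lambda_1}{\kappa+2},\frac\kappa2\Big\}.
\]
The bounded function $|\uu|^2$ satisfies $(\A-D_t)|\uu|^2=2|\nabla\uu|^2+2\langle S\uu,\uu\rangle$. By It\^o's formula, localization and monotone convergence, for $0\le s<t$,
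\[
|\uu(t)|^2+2\int_s^tT(t-r)\big(|\nabla\uu|^2+\langle S\uu,\uu\rangle\big)(r)\,dr\le T(t-s)|\uu(s)|^2.
\]
Integrating against $\mu$, we find that the continuous function $\mathcal E(t)=\int|\uu(t)|^2d\mu$ satisfies $\mathcal E(t)+2\omega\int_s^t\mathcal E\,dr\le\mathcal E(s)$. This gives the assertion.
\end{proof}

\begin{example}
Let $\mathscr H(x,y)$ be a smooth function on $\R^{d_1}\times\R^{d_2}=\R^d$, convex in $x$ and concave in $y$. The descent--ascent drift $b=(-\nabla_x\mathscr H,\nabla_y\mathscr H)$ is dissipative, and in general it is not a gradient. Suppose that $\langle b(z),z\rangle\le\beta-\alpha|z|$ for some $\alpha,\beta>0$. Then $\A|z|^2\le2(d+\beta-\alpha|z|)$, and the Krylov--Bogoliubov argument gives an invariant probability measure with $\int|z|\,d\mu\le(d+\beta)/\alpha$. Its isoperimetric profile is concave, and
\[
\lambda_1\ge\Big(\frac\alpha{112(d+\beta)}\Big)^2.
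\]
No strict convexity and no bound on the derivatives of $\mathscr H$ are needed.
\end{example}

\appendix
\section{A semiconcavity criterion}

\begin{lemm}\label{lem-app}
Let $f:(0,1)\to(0,+\infty]$ be lower semicontinuous and not identically $+\infty$, and let $\Theta:(0,1)\to\R$ be locally bounded. Assume that $J''(v)\le\Theta(v)$ whenever $J$ touches $f$ from below at $v$. Then $f$ is finite and locally semiconcave. If $\Theta$ is continuous, then $f''\le\Theta$ in the sense of distributions.
\end{lemm}

\begin{proof}
Fix $[a,b]\subset(0,1)$, and set $M=\sup_{[a,b]}\Theta$ and $g(v)=f(v)-Mv^2/2$. Let $a\le a'<b'\le b$, and let $L$ be an affine function with $L\le g$ at $a'$ and $b'$. We claim that $L\le g$ on $[a',b']$. Otherwise, for small $\varepsilon>0$, the function $g(v)-L(v)-\varepsilon(v-a')(v-b')$ attains a negative minimum at an interior point. At that point a quadratic polynomial with second derivative $M+2\varepsilon$ touches $f$ from below, which contradicts the assumption.

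Suppose that $f(v_*)<+\infty$ and $f(a')=+\infty$, say with $a'<v_*$. Choose $b'\in(v_*,1)$ and apply the claim with $L(b')$ fixed and $L(a')$ arbitrarily large. This gives $f(v_*)=+\infty$, a contradiction. The case $a'>v_*$ is symmetric. Thus $f$ is finite, and the claim says that $g$ is concave, that is, $f''\le\sup_{[a,b]}\Theta$ in $(a,b)$. If $\Theta$ is continuous, a partition of unity subordinate to short intervals gives $f''\le\Theta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAL}
D. Addona, L. Angiuli, L. Lorenzi, \emph{On invariant measures associated to weakly coupled systems of Kolmogorov equations}, arXiv preprint (2017).

\bibitem{ADG}
L. Ambrosio, S. Di Marino, N. Gigli, \emph{Perimeter as relaxed Minkowski content in metric measure spaces}, Nonlinear Anal. {\bf 153} (2017), 78--88.

\bibitem{AGS}
L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Metric measure spaces with Riemannian Ricci curvature bounded from below}, Duke Math. J. {\bf 163} (2014), 1405--1490.

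\bibitem{AH}
L. Ambrosio, S. Honda, \emph{New stability results for sequences of metric measure spaces with uniform Ricci bounds from below}, in: Measure theory in non-smooth spaces, De Gruyter, 2017, 1--51.

\bibitem{AM}
L. Ambrosio, A. Mondino, \emph{Gaussian-type isoperimetric inequalities in $\RCD(K,\infty)$ probability spaces for positive $K$}, Rend. Lincei Mat. Appl. {\bf 27} (2016), 497--514.

\bibitem{APPS}
G. Antonelli, E. Pasqualetto, M. Pozzetta, D. Semola, \emph{Sharp isoperimetric comparison on non-collapsed spaces with lower Ricci bounds}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 58} (2025).

\bibitem{BGL}
D. Bakry, I. Gentil, M. Ledoux, Analysis and geometry of Markov diffusion operators, Springer, 2014.

\bibitem{BL}
D. Bakry, M. Ledoux, \emph{L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator}, Invent. Math. {\bf 123} (1996), 259--281.

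\bibitem{BP}
C. Bavard, P. Pansu, \emph{Sur le volume minimal de $\R^2$}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 19} (1986), 479--490.

\bibitem{Bayle}
V. Bayle, Propri\'et\'es de concavit\'e du profil isop\'erim\'etrique et applications, Ph.D. thesis, Universit\'e Joseph Fourier, Grenoble, 2003.

\bibitem{Bob}
S.G. Bobkov, \emph{Isoperimetric and analytic inequalities for log-concave probability measures}, Ann. Probab. {\bf 27} (1999), 1903--1921.

\bibitem{DM}
N. De Ponti, A. Mondino, \emph{Sharp Cheeger--Buser type inequalities in $\RCD(K,\infty)$ spaces}, J. Geom. Anal. {\bf 31} (2021), 2416--2438.

\bibitem{EKS}
M. Erbar, K. Kuwada, K.-T. Sturm, \emph{On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces}, Invent. Math. {\bf 201} (2015), 993--1071.

\bibitem{GRS}
N. Gozlan, C. Roberto, P.-M. Samson, \emph{From concentration to logarithmic Sobolev and Poincar\'e inequalities}, J. Funct. Anal. {\bf 260} (2011), 1491--1522.

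\bibitem{KLS}
R. Kannan, L. Lov\'asz, M. Simonovits, \emph{Isoperimetric problems for convex bodies and a localization lemma}, Discrete Comput. Geom. {\bf 13} (1995), 541--559.

\bibitem{Led}
M. Ledoux, \emph{From concentration to isoperimetry: semigroup proofs}, Contemp. Math. {\bf 545} (2011), 155--166.

\bibitem{M09}
E. Milman, \emph{On the role of convexity in isoperimetry, spectral gap and concentration}, Invent. Math. {\bf 177} (2009), 1--43.

\bibitem{M11}
E. Milman, \emph{Isoperimetric bounds on convex manifolds}, Contemp. Math. {\bf 545} (2011), 195--208.

\bibitem{Mon}
P. Monmarch\'e, \emph{Wasserstein contraction and Poincar\'e inequalities for elliptic diffusions with high diffusivity}, Ann. H. Lebesgue {\bf 6} (2023), 941--973.

\bibitem{MW}
P. Monmarch\'e, S. Wang, \emph{Logarithmic Sobolev inequalities for non-equilibrium steady states}, arXiv preprint (2024).

\bibitem{Sav}
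G. Savar\'e, \emph{Self-improvement of the Bakry--\'Emery condition and Wasserstein contraction of the heat flow in $\RCD(K,\infty)$ metric measure spaces}, Discrete Contin. Dyn. Syst. {\bf 34} (2014), 1641--1661.

\bibitem{SZ}
P. Sternberg, K. Zumbrun, \emph{On the connectivity of boundaries of sets minimizing perimeter subject to a volume constraint}, Comm. Anal. Geom. {\bf 7} (1999), 199--220.

\bibitem{Vil}
C. Villani, \emph{A short proof of the ``concavity of entropy power''}, IEEE Trans. Inform. Theory {\bf 46} (2000), 1695--1696.

\bibitem{Wang}
F.-Y. Wang, Analysis for diffusion processes on Riemannian manifolds, World Scientific, 2014.

\end{thebibliography}
\end{document}
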